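\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\ch}{\operatorname{ch}}
\newcommand{\chinf}{\ch(X^\infty)}
\newcommand{\chbar}{\overline{\ch}(X)}
\newcommand{\Opp}{\operatorname{Opp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\title[Return probabilities in higher rank]{Return probabilities in higher rank: affine buildings, lattices and the exponent $3/2$}
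\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study symmetric random walks on groups of general type acting properly on possibly exotic affine buildings, and on Zariski-dense discrete subgroups of semisimple Lie groups. For every symmetric admissible measure $\mu$, with spectral radius $\rho$, we prove that $\mu^{*n}(e)=O(\rho^n n^{-3/2})$. We then show that every finite generating set can be enlarged so that the lazy simple random walk satisfies a local limit theorem $\mu^{*n}(g)\sim c(g)\rho^n n^{-3/2}$, whatever the rank. In the Lie case, adding enough long random words works with probability tending to one. This gives local limit theorems on $\SL_d(\bbZ)$, and shows that the exponent of isotropic walks is not an invariant of a higher rank lattice. The proofs combine barycenters of triples of flags, the determinant formula for loop-erased walks and a count of self-avoiding paths.
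\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the probability that a random walk on a discrete group of higher rank returns to its starting point. Ciobotaru and Le Bars \cite{CL} recently developed a boundary theory for groups acting on possibly exotic affine buildings. They used it to study reduced $C^*$-algebras and to describe where random walks go; for lattices in Lie groups, see \cite{CFFT}. Return probabilities are a natural next question on both sides, since they are the moments of the step distribution in the reduced $C^*$-algebra.

We use two tools. Barycenters of triples of flags give an upper bound valid for every symmetric walk. A count of self-avoiding paths gives exact asymptotics for a large family of walks, and shows that the bound is sharp.

\subsection{Groups and local limit theorems}

Following \cite{CL}, a group of automorphisms of an affine building $X$ is \emph{of general type} if it contains a strongly regular hyperbolic element, and every non-empty closed invariant subset of $\chinf$ contains a chamber opposite any finitely many given chambers at infinity. We consider finitely generated groups $\Gamma$ of two kinds.
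\begin{enumerate}
\item[(B)] $\Gamma$ acts properly on a uniformly locally finite affine building, is of general type, and has no non-trivial finite normal subgroup.
\item[(L)] $\Gamma$ is a Zariski-dense discrete subgroup of a non-trivial connected semisimple Lie group with trivial center and no compact factor.
\end{enumerate}
Cocompact lattices of thick irreducible locally finite affine buildings, exotic or not, are of kind (B); see \cite[Proposition~6.1 and Lemma~2.3]{CL}. The groups $\mathrm{PSL}_d(\bbZ)$, $d\geq2$, are of kind (L).

A probability measure $\mu$ on $\Gamma$ is \emph{admissible} if its support generates $\Gamma$ as a semigroup. For symmetric $\mu$, the spectral radius $\rho$ is the norm of $\mu$ in $C^*_r(\Gamma)$. A \emph{local limit theorem} with exponent $\alpha$ is an asymptotic formula
\[\mu^{*n}(g)\sim c(g)\,\rho^n\,n^{-\alpha}.\]
For finitely supported symmetric aperiodic admissible measures, it holds with $\alpha=3/2$ on free groups \cite{Lal} and on all non-elementary hyperbolic groups \cite{GL,Gou}. See \cite{Dus} for relatively hyperbolic groups.

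In higher rank, the known results come from harmonic analysis on the ambient space. They cover absolutely continuous measures on semisimple Lie groups \cite{Bou} and isotropic walks on affine buildings \cite{CW,Par}. In both cases the exponent is half the rank plus the number of positive indivisible roots. It is thus $4$ in type $A_2$. To the best of our knowledge, no local limit theorem was known for any finitely supported admissible measure on $\SL_3(\bbZ)$, or for a non-isotropic one on a lattice of an irreducible affine building of rank at least two.

\subsection{A universal bound}

Our first result requires no moment or support condition.

\begin{thm}[Universal bound]\label{thm bound}
Let $\Gamma$ be of kind \textup{(B)} or \textup{(L)}, and let $\mu$ be a symmetric admissible probability measure on $\Gamma$. There is $C>0$ such that
\[\mu^{*n}(g)\leq C\rho^n n^{-3/2}\qquad\text{for all } g\in\Gamma \text{ and } n\geq1.\]
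\end{thm}

The proof establishes one half of the differential inequality used by Gou\"ezel and Lalley \cite{GL} in hyperbolic geometry. The barycenter map of \cite{CL} replaces the center of a thin triangle.

\subsection{Local limit theorems}

From now on, \emph{generating sets} are finite, symmetric and do not contain $e$. A probability measure is \emph{balanced} on a generating set $\Sigma$ if it is symmetric, its support is $\Sigma\cup\{e\}$, and $\mu(s)\leq2\mu(s')$ for all $s,s'\in\Sigma$. The lazy simple random walk is an example. The following is our main result.

\begin{thm}[Local limit theorem]\label{thm llt}
Let $\Gamma$ be of kind \textup{(B)} or \textup{(L)}. Every generating set $\Sigma_0$ of $\Gamma$ is contained in a generating set $\Sigma$ such that every measure $\mu$ balanced on $\Sigma$ satisfies
\begin{equation}\label{eq llt}
\mu^{*n}(g)\sim c\,\varphi(g)\,\rho^n\,n^{-3/2}\qquad\text{for all } g\in\Gamma.
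\end{equation}
Here $c>0$, and $\varphi$ is a positive, positive definite function with $\varphi(e)=1$ and $\mu*\varphi=\rho\varphi$.
\end{thm}

The proof also shows that the spectral measure of $\mu$ has a square-root edge: the mass of $[\rho-t,\rho]$ is asymptotic to a positive multiple of $t^{3/2}$ as $t\to0$. Lifting a measure uniformly along a finite normal subgroup preserves the asymptotics \eqref{eq llt}, so we obtain local limit theorems on every $\SL_d(\bbZ)$, $d\geq2$.

In the Lie case, such generating sets are typical in the following sense.

\begin{thm}[Random generating sets]\label{thm generic}
Let $\Gamma$ be of kind \textup{(L)}, let $\Sigma_0$ be a generating set and let $\mu_0$ be a finitely supported admissible measure. There is $p_0$ such that the following holds for $p\geq p_0$. If $s_1,\dots,s_p$ are independent with law $\mu_0^{*N}$, then
\[\Sigma=\Sigma_0\cup\{s_1^{\pm1},\dots,s_p^{\pm1}\}\]
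satisfies the conclusion of Theorem~\ref{thm llt} with probability tending to $1$ as $N\to\infty$.
\end{thm}

Gerl conjectured that the exponent of a symmetric walk depends only on the group. Cartwright \cite{Car} found counterexamples among free products of free abelian groups. We obtain counterexamples among higher rank lattices with property (T), including the arithmetic and exotic groups of \cite{CMSZ}.

\begin{cor}\label{cor gerl}
Let $\Gamma$ act simply transitively, by type-rotating automorphisms, on the vertices of a thick locally finite building of type $\tilde A_r$, $r\geq2$. Then $\Gamma$ has two Cayley graphs on which the lazy simple random walks satisfy local limit theorems with exponents $r(r+2)/2$ and $3/2$ respectively.
\end{cor}

\begin{proof}
The first is the $1$-skeleton of the building \cite{CW,Par}. The second is given by Theorem~\ref{thm llt}.
\end{proof}

\subsection{Self-avoiding paths}

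Theorem~\ref{thm llt} rests on a criterion valid in any group. Given a generating set $\Sigma$, let $N_m(x)$ be the number of paths of length $m$ from $e$ to $x$ in the Cayley graph that use no edge twice.

\begin{thm}[Criterion]\label{thm criterion}
Let $\Sigma$ be a generating set of a group $\Gamma$. Suppose that
\[N_m(x)\leq\bigl(10^{-5}\,|\Sigma|^{1/2}\bigr)^m\qquad\text{for all } m\geq1 \text{ and } x\in\Gamma.\]
Then every measure balanced on $\Sigma$ satisfies \eqref{eq llt}.
\end{thm}

The proof starts from the classical determinant formula for loop-erased walks \cite[Chapter~9]{LL}. As in the theory of free products \cite[\S\S9 and 17]{Woe}, we regard the spectral parameter as a function of the diagonal Green function. The model to keep in mind is the square-root edge of a sum of many free variables \cite{BV}.

To verify the criterion, we add long regular elements in general position. Such Schottky sets go back to \cite{AMS}, and were used for random walks in \cite{Gou22}. A higher rank lattice is full of flats, so long cycles cannot be avoided. We show that they are rare. If a long path does not retrace its edges and has prescribed endpoints, then noticeably more than half of its letters are determined by the others, up to boundedly many choices each (Proposition~\ref{prop count}).

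\subsection{Further developments}

By Corollary~\ref{cor gerl}, Theorem~\ref{thm llt} cannot hold for all generating sets, and those we construct are very large. We do not determine the exponent for the elementary generators of $\SL_3(\bbZ)$, or for small perturbations of an isotropic walk. For these we only have Theorem~\ref{thm bound}. It would be interesting to know whether every exponent other than $3/2$ is unstable under perturbation in rank two.

\section{Affine buildings}\label{section buildings}

We refer to \cite{AB} for buildings and to \cite{CC} for strongly regular hyperbolic elements. Let $X$ be a uniformly locally finite affine building with its complete system of apartments. Automorphisms are isometric, but need not preserve types. Let $d$ be the gallery distance on the set of chambers $\ch(X)$, fix a chamber $c_0$, and put
\[\delta(x,y,z)=d(x,y)+d(y,z)-d(x,z).\]

\subsection{Regular galleries}

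A minimal gallery is \emph{full} if, in an apartment containing it, it crosses a wall of every parallel class. It is \emph{$K$-regular} if all its subgalleries of length $K$ are full. A generic segment or ray in an apartment runs through the chambers of a minimal gallery. This gallery is $K$-regular, where $K$ depends only on $X$ and on a positive lower bound for the angles between the segment and the walls.

\begin{lem}\label{lem gluing}
Let $p,q,r$ be consecutive galleries. If $pq$ and $qr$ are minimal and $q$ is full, then $pqr$ is minimal.
\end{lem}

\begin{proof}
Minimality depends only on the type of a gallery, so we may work in the Coxeter complex. There, a gallery is minimal if and only if it crosses all walls of each parallel class in the same direction. For each class, $p$ and $r$ cross walls in the direction in which $q$ does.
\end{proof}

\begin{lem}\label{lem straight}
Let $y,z$ be joined by a $K$-regular gallery of length $n\geq2K$. If $\delta(x,y,z)$ and $\delta(y,z,w)$ are at most $n/(8K)$, then
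\[d(x,w)-d(y,w)=d(x,z)-d(y,z).\]
\end{lem}

\begin{proof}
Along the gallery, $d(x,\cdot)$ increases at all but at most $\delta(x,y,z)$ steps. The first half contains at least $n/(4K)$ disjoint blocks of $K$ steps. So $d(x,\cdot)$ increases throughout one of them, say $q$. Similarly, $d(w,\cdot)$ decreases throughout a block $q'$ in the second half. Let $c$ be the first chamber of $q'$. By Lemma~\ref{lem gluing}, there is a minimal gallery from $x$ to $z$ through $q$ and $c$, and one from $y$ to $w$ through $q$, $c$ and $q'$. A further application gives a minimal gallery from $x$ to $w$ through $c$. Both sides of the formula therefore equal $d(x,c)-d(y,c)$.
\end{proof}

\subsection{Chambers at infinity}

For $z\in\ch(X)$, put $\beta_z(x)=d(x,z)-d(c_0,z)$. Let $z$ go to infinity in a sector representing $\xi\in\chinf$, moving away from all its walls. Then $\beta_z$ converges pointwise to a function $\beta_\xi$ depending only on $\xi$. The map $\xi\mapsto\beta_\xi$ is a topological embedding of $\chinf$, which is compact and totally disconnected for the cone topology; see \cite{CLe}. We give
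\[\chbar=\ch(X)\cup\chinf\]
the topology of pointwise convergence of these functions. Automorphisms act on it by homeomorphisms.

Generic rays give two further facts. There is $K_0$ such that every $\xi\in\chinf$ is the limit of a $K_0$-regular gallery issued from $c_0$. Every chamber lies on a minimal gallery issued from $c_0$ and converging to a chamber at infinity.

Lemma~\ref{lem straight} has the following consequence. If $c_0$ and $z$ are joined by a $K$-regular gallery of length $n\geq2K$, then
\begin{equation}\label{eq shadow}
\delta(c_0,z,w)\leq \frac n{8K}\quad\Longrightarrow\quad\beta_w=\beta_z\ \text{ on the ball } B\Bigl(c_0,\frac n{16K}\Bigr).
\end{equation}

We write $\Opp(\eta)$ for the set of chambers at infinity opposite $\eta$. Opposition is an open relation.

\begin{lem}\label{lem opposite}
Let $\eta,\xi\in\chinf$ be opposite. Then $\delta(x,c_0,z)$ is bounded when the chambers $x$ and $z$ range over suitable neighborhoods of $\eta$ and $\xi$ in $\chbar$.
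\end{lem}

\begin{proof}
In the apartment spanned by $\eta$ and $\xi$, take a full gallery $(e_0,\dots,e_n)$ along a generic line from $\eta$ to $\xi$. For $x$ near $\eta$ and $z$ near $\xi$, we have $d(x,e_n)=d(x,e_0)+n$ and $d(e_0,z)=n+d(e_n,z)$. Lemma~\ref{lem gluing} gives $\delta(x,e_0,z)=0$. Hence $\delta(x,c_0,z)\leq2d(c_0,e_0)$.
\end{proof}

\begin{lem}\label{lem srh}
Let $g$ be strongly regular hyperbolic, with attracting and repelling chambers $g^\pm$. There is $K$, depending only on $g$ and $X$, such that:
\begin{enumerate}
\item for every automorphism $a$ and chamber $c$, the chambers $c_0$ and $ag^Nc$ are joined by a $K$-regular gallery for large $N$, and $ag^Nc\to ag^+$;
\item $g^N\xi\to g^+$ uniformly on compact subsets of $\Opp(g^-)$.
\end{enumerate}
\end{lem}

\begin{proof}
The vector distance is $1$-Lipschitz in each variable. So the vector distance from a point of $c_0$ to a point of $ag^Nc$ is within $O(1)$ of $N$ times the translation vector of $g$, up to a diagram automorphism. This vector is regular, which gives $K$. If $c$ lies in the translation apartment of $g$, then $g^Nc\to g^+$. By \eqref{eq shadow} the same holds for every $c$, and (1) follows.

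Let $V\subseteq\Opp(g^-)$ be compact. By Lemma~\ref{lem opposite},
\[\delta(c_0,g^Nc_0,g^Nz)=\delta(g^{-N}c_0,c_0,z)\]
is bounded for large $N$ and all chambers $z$ in a neighborhood of $V$. Apply \eqref{eq shadow} and let $z$ tend to a point of $V$ to obtain (2).
\end{proof}

\subsection{Groups of general type}

Let $\Gamma$ be of kind (B). Its flag limit set $\Lambda$ is the closure of the set of attracting chambers of its strongly regular hyperbolic elements. We use the following results of \cite{CL}.
\begin{enumerate}[label=(G\arabic*)]
\item The set $\Lambda$ is perfect, and $\Gamma$ acts minimally on it \cite[Theorem~1.1]{CL}.
\item There are $g_n\in\Gamma$ and $\xi^+\in\Lambda$ such that $g_n\xi\to\xi^+$ for every $\xi\in\chinf$ \cite[Proposition~6.4]{CL}.
\item The set $\Lambda$ contains a triple $\calT$ of pairwise opposite chambers with the following property. The sum $F_\calT$ of the $\mathrm{CAT}(0)$ distances to the three apartments they span is a convex function with non-empty bounded minimum set \cite[Corollary~6.5 and proof of Proposition~5.3]{CL}.
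\end{enumerate}
The \emph{barycenter} of $\calT$ is the circumcenter of this minimum set. By (G1) and (G2), there is no invariant probability measure on $\Lambda$, so $\Gamma$ is non-amenable.

\begin{Def}
A \emph{wandering triple} for an action of $\Gamma$ on a compact space consists of non-empty open sets $U_1,U_2,U_3$ such that only finitely many $h\in\Gamma$ satisfy $hU_i\cap U_i\neq\emptyset$ for $i=1,2,3$.
\end{Def}

\begin{lem}\label{lem wandering}
The action of $\Gamma$ on $\Lambda$ has a wandering triple and is topologically free.
\end{lem}

\begin{proof}
Let $\calT$ be as in (G3). If $\calT'$ is close enough to $\calT$, its three apartments coincide with those of $\calT$ on any prescribed ball. So $F_{\calT'}=F_\calT$ on a ball containing the minimum set of $F_\calT$ in its interior. By convexity, the two functions have the same minimum set. The barycenter is therefore constant on a neighborhood $U_1\times U_2\times U_3$ of $\calT$ in $\Lambda^3$. An element $h$ with $hU_i\cap U_i\neq\emptyset$ for all $i$ fixes this point, and there are finitely many such elements.

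For topological freeness we adapt \cite[Proposition~6.8]{CL}. Suppose that $h$ fixes a non-empty open subset $U$ of $\Lambda$ pointwise. By minimality we may assume that $\xi^+\in U$ in (G2). Each point of $\Lambda$ is then fixed by $g_n^{-1}hg_n$ for large $n$. In particular these elements eventually lie in the finite stabilizer of $\calT$. One of them occurs infinitely often, and it fixes $\Lambda$ pointwise. The kernel of the action on $\Lambda$ is a finite normal subgroup, hence trivial. Thus $h=e$.
\end{proof}

\section{Barycenters and return probabilities}

This section proves Theorem~\ref{thm bound}.

\begin{prop}\label{prop tripod}
Let $\Gamma$ be a finitely generated non-amenable group acting minimally on a compact space $\Lambda$ with a wandering triple. Then the conclusion of Theorem~\ref{thm bound} holds for $\Gamma$.
\end{prop}

\begin{proof}
For $z\in(\rho,2]$, let $G=\sum_{n\geq0}z^{-n-1}\mu^{*n}$ and $m_k(z)=G^{*k}(e)$. Constants below do not depend on $z$. Since $\Gamma$ is non-amenable, $G(e)$ is bounded, by a theorem of Guivarc'h \cite[Theorem~7.8]{Woe}. We also have the elementary inequalities
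\[G(x^{-1}y)\geq\frac{G(x)G(y)}{G(e)},\qquad G(fx)\geq c_f\,G(x),\]
where $c_f>0$ depends on $f\in\Gamma$. The first follows by considering paths through $e$, and the second from admissibility.

Let $U_1,U_2,U_3$ be a wandering triple. Fix $\xi\in\Lambda$ and put $O_i=\{x\in\Gamma: x\xi\in U_i\}$. Finitely many translates of $U_i$ cover $\Lambda$, so finitely many left translates of $O_i$ cover $\Gamma$. Hence
\[\sum_{x\in O_i}G(x)^2\geq c\,m_2.\]
Each orbit of the diagonal left action of $\Gamma$ on $\Gamma^3$ meets $O_1\times O_2\times O_3$ in at most $M$ points, where $M$ is the number of elements $h$ in the definition of a wandering triple. Now $m_3$ is the sum over these orbits of $G(x_1^{-1}x_2)G(x_2^{-1}x_3)G(x_3^{-1}x_1)$. Therefore
\[M\,m_3\geq G(e)^{-3}\prod_{i=1}^3\sum_{x\in O_i}G(x)^2\geq c'\,m_2^3.\]
Since $m_2'=-2m_3$, the derivative of $m_2^{-2}$ is bounded below by a positive constant. Thus $m_2(z)\leq C(z-\rho)^{-1/2}$.

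The sequence $\rho^{-2n}\mu^{*2n}(e)$ is non-increasing by the spectral theorem. With $z=\rho(1+1/n)$, we obtain
\[c''n^2\rho^{-2n}\mu^{*2n}(e)\leq\sum_{k\geq0}(k+1)z^{-k-2}\mu^{*k}(e)=m_2(z)\leq C'n^{1/2}.\]
This is the required bound at $e$ for even times. The general case follows from $\mu^{*(a+b)}(g)^2\leq\mu^{*2a}(e)\,\mu^{*2b}(e)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm bound}]
For kind (B), apply Lemma~\ref{lem wandering}. For kind (L), the group is non-amenable by the Tits alternative. Let $H$ be the ambient group, and let $P=MAN$ and $P^-$ be opposite minimal parabolic subgroups.

Let $N'\subseteq N$ be the set of elements whose logarithm has a non-zero component in every simple restricted root space. Conjugation by $MA$ multiplies the norms of these components by the simple root characters, so $MA$ acts properly on $N'$. Hence $H$ acts properly on the open set of $H$-translates of the triples $(P,P^-,nP^-n^{-1})$, $n\in N'$. The complement of this set in $(H/P)^3$ lies in a proper algebraic subset.

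Let $\Lambda\subseteq H/P$ be a minimal non-empty closed $\Gamma$-invariant set. Its Zariski closure is $H$-invariant, so $\Lambda$ is Zariski-dense and $\Lambda^3$ meets the open set above. As $\Gamma$ is discrete, this gives a wandering triple.
\end{proof}

\section{Loop erasure and the local limit theorem}

This section proves Theorem~\ref{thm criterion}, and we keep its hypotheses. For $s\in\Sigma$, put
\[w(s)=\mu(s)\Bigl(\sum_{t\in\Sigma}\mu(t)^2\Bigr)^{-1/2}.\]
Thus $\sum w(s)^2=1$ and $w(s)\leq2|\Sigma|^{-1/2}$. Let $A$ be convolution by $w$ on $\ell^2(\Gamma)$, and let $r=\|A\|$ be the top of its spectrum. For $z>r$, let $G_z=(z-A)^{-1}$. We regard the operator powers $G_z^k$ as functions on $\Gamma$. They are positive, symmetric and positive definite.

\subsection{The determinant formula}

For $x\neq e$, let $\calS(x)$ be the set of self-avoiding paths $\gamma=(\gamma_0,\dots,\gamma_m)$ from $e$ to $x$. Write $|\gamma|=m$, and let $w(\gamma)$ be the product of the weights of the steps. For a function $f$ on $\Gamma$, let $f_\gamma$ be the matrix $(f(\gamma_i^{-1}\gamma_j))_{0\leq i,j\leq m}$.

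\begin{lem}\label{lem lerw}
For $z>r$ and $x\neq e$,
\begin{equation}\label{eq lerw}
G_z(x)=\sum_{\gamma\in\calS(x)}w(\gamma)\det(G_z)_\gamma.
\end{equation}
\end{lem}

\begin{proof}
The value $G_z(x)$ is a sum over paths from $e$ to $x$, with weight $w(s)$ for each step and $z^{-1}$ for each visit to a vertex. Decompose a path at its successive last exits. It consists of a self-avoiding path $\gamma$ together with, for each $j$, a loop at $\gamma_j$ avoiding $\gamma_0,\dots,\gamma_{j-1}$. This decomposition is unique. By the Schur complement formula, the total weight of the loops at $\gamma_j$ is the ratio of the leading principal minors of $(G_z)_\gamma$ of sizes $j+1$ and $j$. These ratios telescope.
\end{proof}

Put $\eps=1/100$. The hypothesis on $N_m$ gives
\begin{equation}\label{eq small}
\sup_{x\neq e}\sum_{\gamma\in\calS(x)}256^{|\gamma|}w(\gamma)\leq\eps,\qquad
\sum_{s\in\Sigma}w(s)\sum_{\substack{\gamma\in\calS(s)\\|\gamma|\geq2}}256^{|\gamma|}w(\gamma)\leq\eps.
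\end{equation}
For the second sum, close $\gamma$ by the edge from $s$ to $e$ and use the bound on $N_m(e)$.

\begin{lem}\label{lem det}
Let $f$ be positive definite with $f(e)\leq2$, and let $0\leq k\leq3$ and $|\gamma|\geq1$. The $k$-th differential of $\det$ at $f_\gamma$, evaluated on matrices with entries bounded by $a_1,\dots,a_k$, is at most $256^{|\gamma|}a_1\cdots a_k$ in absolute value.
\end{lem}

\begin{proof}
Let $n=|\gamma|+1$. The matrix $f_\gamma$ is a Gram matrix of vectors of norm at most $\sqrt2$, so all its minors are bounded by $2^n$. The differential is a sum of at most $n^{2k}$ terms, each a minor times one entry of each direction. Finally $n^62^n\leq256^{n-1}$.
\end{proof}

\subsection{The Green function in terms of its diagonal value}

The map $z\mapsto u=G_z(e)$ is a decreasing analytic bijection from $(r,\infty)$ to an interval $(0,u_c)$. Write $z(u)$ for its inverse and $g_u=G_{z(u)}$. Primes denote derivatives in $u$. We have
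\begin{equation}\label{eq deriv}
z'(u)=-\frac1{G_z^2(e)},\qquad g_u'=\frac{G_z^2}{G_z^2(e)}.
\end{equation}
In particular $g_u'$ is positive definite and $\|g'_u\|_\infty=1$.

\begin{prop}\label{prop smooth}
We have $u_c\leq3/2$. As $u\to u_c$, the functions $g_u'$ converge uniformly, $z'(u)$ converges, and $z''(u)$ converges to a positive number.
\end{prop}

\begin{proof}
Let $u<\min(u_c,2)$. The map $u\mapsto g_u$ is analytic with values in $\ell^\infty(\Gamma)$. By Lemma~\ref{lem det} and \eqref{eq small}, we may differentiate \eqref{eq lerw} three times term by term. Since $g_u(e)=u$, both $g_u''$ and $g_u'''$ vanish at $e$. Hence
\[\|g_u''\|_\infty\leq\eps\bigl(\|g_u''\|_\infty+1\bigr),\qquad
\|g_u'''\|_\infty\leq\eps\bigl(\|g_u'''\|_\infty+3\|g_u''\|_\infty+1\bigr).\]
Both norms are therefore at most $2\eps$. It follows that $\det(g_u)_\gamma$ and its first three derivatives are bounded by $2\cdot256^{|\gamma|}$. In particular $|g_u^{(k)}(x)|\leq2\eps$ for $x\neq e$ and $0\leq k\leq3$.

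Evaluating $(z-A)G_z$ at $e$ gives
\[u\,z(u)=1+\sum_{s\in\Sigma}w(s)g_u(s).\]
The path of length one contributes $w(s)(u^2-g_u(s)^2)$ to $g_u(s)$. Thus $u\,z(u)=1+u^2+E(u)$, where
\[E(u)=-\sum_sw(s)^2g_u(s)^2+\sum_sw(s)\sum_{\substack{\gamma\in\calS(s)\\|\gamma|\geq2}}w(\gamma)\det(g_u)_\gamma.\]
By the bounds above, $|E^{(k)}|\leq32\eps^2+2\eps\leq3\eps$ for $0\leq k\leq3$. Now
\[0>u^2z'(u)=u^2-1+uE'-E\geq u^2-1-9\eps,\]
which forces $u_c\leq3/2$. The bounds on $g_u''$ and $E'''$ give the asserted limits. Finally $uz''=2+E''-2z'\geq1$.
\end{proof}

\begin{prop}\label{prop critical}
We have $z'(u)\to0$ as $u\to u_c$.
\end{prop}

\begin{proof}
Suppose not. By \eqref{eq deriv}, $G_z^2(e)/u$ stays bounded as $z\to r$. We show that the Taylor series of $G_{z-t}(e)$ in $t$ then converges for some $t>0$ independent of $z$.

Fix $z$ close to $r$ and $t>0$. For $j\geq0$, put
\[H_j=\sum_{i=1}^jt^iG_z^{i+1},\qquad\Delta_j=H_j(e).\]
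The function $H_j$ is positive definite, so $\|H_j\|_\infty=\Delta_j$. For bounded $f$ and $x\neq e$, let $\calL f(x)$ be the differential of the right side of \eqref{eq lerw} at $G_z$ in the direction $f$. Then $|\calL f(x)|\leq\eps\|f\|_\infty$, and $g_u'=\calL g_u'$ away from $e$.

If $M_0,M_1,\dots$ are positive semidefinite, the polynomial $\det(\sum x_iM_i)$ has non-negative coefficients, by the Cauchy--Binet formula. We may therefore expand \eqref{eq lerw} at $z-t$ as a power series in $t$ and compare coefficients. Add up the terms of orders $1,\dots,j+1$. Those which are non-linear in $G_{z-t}-G_z$ involve only the summands of $H_j$. Their sum $Q(x)$ is thus at most the second-order Taylor remainder of the right side of \eqref{eq lerw} at $G_z$, for the increment $H_j$.

Suppose that $\Delta_j\leq1/2$. Then $u+\Delta_j\leq2$, so Lemma~\ref{lem det} bounds this remainder. For $x\neq e$ we get
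\[H_{j+1}(x)=\calL H_{j+1}(x)+Q(x),\qquad0\leq Q(x)\leq\eps\Delta_j^2.\]
The function $f=H_{j+1}-\Delta_{j+1}g_u'$ vanishes at $e$ and satisfies $f=\calL f+Q$ elsewhere. Hence $\|f\|_\infty\leq\Delta_j^2$. Apply $z-A$ to $f$ and evaluate at $e$:
\[t(u+\Delta_j)-\Delta_{j+1}\frac u{G_z^2(e)}=-\sum_sw(s)f(s).\]
It follows that $\Delta_{j+1}\leq B(t+\Delta_j^2)$, where $B\geq1$ does not depend on $z$, $t$ or $j$.

Take $t=1/(4B^2)$. By induction, $\Delta_j\leq1/(2B)$ for all $j$. If $\sigma$ is the spectral measure of $A$ for the canonical trace, this says that
\[\int\sum_{i\geq1}t^i(z-\lambda)^{-i-1}\,d\sigma(\lambda)<\infty.\]
The trace is faithful, so $r$ lies in the support of $\sigma$. The integral is therefore infinite when $z-r<t$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm criterion}]
Let $\kappa>0$ be the limit of $z''$ and let $\varphi$ be the limit of $g_u'$. By Propositions~\ref{prop smooth} and~\ref{prop critical},
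\[z(u)-r\sim\tfrac\kappa2(u_c-u)^2,\qquad -z'(u)\sim\kappa(u_c-u).\]
By \eqref{eq deriv}, as $z\to r$,
\[\sqrt{2\kappa(z-r)}\;G_z^2(x)\longrightarrow\varphi(x).\]
The function $\varphi$ is non-negative and positive definite, with $\varphi(e)=1$. Since $(z-A)g_u'=G_z/G_z^2(e)\to0$, we have $A\varphi=r\varphi$. As $\Sigma$ generates $\Gamma$, it follows that $\varphi>0$ everywhere.

Let $\sigma_v$ be the spectral measure of $A$ at the vector $v=1_e$ or $v=1_e+1_x$. Put $a_v=1$ or $a_v=2+2\varphi(x)$ accordingly. We have shown that
\[\int(z-\lambda)^{-2}\,d\sigma_v(\lambda)\sim a_v\bigl(2\kappa(z-r)\bigr)^{-1/2}.\]
Karamata's Tauberian theorem \cite[\S1.7]{BGT} gives
\[\sigma_v([r-t,r])\sim\frac{4a_v}{3\pi\sqrt{2\kappa}}\,t^{3/2}\qquad(t\to0).\]
(The integral is the Laplace transform at $z-r$ of $y\hat\sigma(y)$, where $\hat\sigma(y)=\int e^{-y(r-\lambda)}d\sigma_v(\lambda)$ is monotone. Apply the Laplace form of the theorem twice.)

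Write $\mu=\mu(e)1_e+bw$ with $b>0$, so that $\rho=\mu(e)+br$. Since $\mu(e)>0$, we have $|\mu(e)+b\lambda|<\rho$ for $\lambda\in[-r,r)$. Integration by parts gives
\[\int(\mu(e)+b\lambda)^n\,d\sigma_v(\lambda)\sim c\,a_v\,\rho^nn^{-3/2},\]
with $c>0$ independent of $v$. The left side is $\mu^{*n}(e)$ or $2\mu^{*n}(e)+2\mu^{*n}(x)$. Subtracting yields \eqref{eq llt}.
\end{proof}

\section{Schottky sets and self-avoiding paths}

Let $\ell\colon\Gamma\to[0,\infty)$ be a length function: it is symmetric, subadditive and vanishes at $e$. Put
\[\delta(a,b)=\ell(a)+\ell(b)-\ell(ab),\]
so that $\delta(a,b)=\delta(b^{-1},a^{-1})$. Fix a generating set $\Sigma_0$.

\begin{Def}\label{def schottky}
Let $C\geq1$ and $0<\theta\leq1/2$. A finite symmetric set $S\subseteq\Gamma$ is a \emph{$(C,\theta)$-Schottky set} if there are $L,R>0$, with $R'=R+1\leq\theta L/200$, such that:
\begin{enumerate}[label=(S\arabic*)]
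\item $(1-\theta/200)L\leq\ell(s)\leq L$ for $s\in S$, and $\ell(s)\leq L/2$ for $s\in\Sigma_0$;
\item for every $a\in\Gamma$, at most $C$ elements $s\in S$ satisfy $\delta(a,s)>R$;
\item if $s\in S$, $\delta(a,s)\leq\theta L$ and $\delta(s,b)\leq R$, then $\delta(as,b)\leq R'$;
\item if $s,s'\in S$, $\ell(h)\leq R'$ and $\calO(s)\cap h\calO(s')\neq\emptyset$, then $h=e$ and $s=s'$.
\end{enumerate}
Here $\calO(s)=\{sb:\delta(s,b)\leq\theta L\}$ is the \emph{shadow} of $s$.
\end{Def}

By symmetry, (S2) also bounds the number of $s\in S$ with $\delta(s,b)>R$, for each $b$.

\begin{prop}\label{prop count}
Let $S$ be a $(C,\theta)$-Schottky set of cardinality $D\geq|\Sigma_0|$. For the generating set $\Sigma=\Sigma_0\cup S$, and all $m\geq1$ and $x\in\Gamma$,
\[N_m(x)\leq\bigl(14(C+|\Sigma_0|)\,D^{1/2-\theta/100}\bigr)^m.\]
\end{prop}

\begin{proof}
Put $\eta=\theta/100$. Consider a path $e=x_0,\dots,x_m=x$ that uses no edge twice, with steps $s_t=x_{t-1}^{-1}x_t$. Put $a_t=x^{-1}x_t$ and $f_t=\ell(a_t)$, so that $f_m=0$. We call the step $t$
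\begin{itemize}
\item \emph{up} if $s_t\in S$ and $\delta(a_{t-1},s_t)\leq R$;
\item \emph{down} if $s_t\in S$ and $f_t-f_{t-1}\leq-(1-\theta)L$;
\item \emph{lateral} otherwise.
\end{itemize}
The increment of $f$ is at least $(1-\eta)L$, $-L$ and $-(1-\theta)L$ in the three cases. Let $U$ and $W$ be the numbers of up and lateral steps. Since $f_m\leq f_0$,
\begin{equation}\label{eq balance}
\theta W\leq m-(2-\eta)U.
\end{equation}

\medskip\noindent\emph{Case 1: $U\leq(1/2-\eta)m$.}
Choose the set of up times, and then choose the letters from left to right. By (S2), a step which is not up has at most $C+|\Sigma_0|$ possible letters. The number of paths in this case is at most
\[2^m(C+|\Sigma_0|)^mD^{(1/2-\eta)m}.\]

\medskip\noindent\emph{Case 2: $U>(1/2-\eta)m$.}
Then $U\geq0.49m$, and \eqref{eq balance} gives $W\leq m/40$. We pair up most of the steps, and show that both letters of a pair are almost determined by the letters between them.

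For $y\in[0,L)$, call the points of $y+L\bbZ$ \emph{levels}. An up step $t$ is \emph{marked} if the interval $(f_{t-1}+R',f_t-R')$ contains a level. This interval has length at least $0.98L$. By averaging, we can choose $y$ so that no $f_t$ is a level and at least $0.98U$ steps are marked.

Each step crosses at most one level. Pair a marked step $t$, which crosses the level $\lambda>0$, with the first $t'>t$ such that $f_{t'}<\lambda$. It exists because $f_m=0$. These pairs are disjoint and non-crossing, as in the matching of parentheses. The step $t'$ is not up. Keep only the pairs for which it is down. At least $0.98U-W\geq m/3$ pairs remain.

Let $(t,t')$ be such a pair. Put $s=s_t$, $s'=s_{t'}$ and $h=s_{t+1}\cdots s_{t'-1}$. We claim that
\begin{equation}\label{eq pair}
\begin{aligned}
&\delta(s,h)>R\ \text{ and }\ \delta(sh,s')>R,\qquad\text{or}\\
&\delta(h,s')>R\ \text{ and }\ \delta(s,hs')>R.
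\end{aligned}
\end{equation}
Both $\delta(a_{t-1},s)$ and $\delta(a_{t'},s'^{-1})$ are at most $\theta L$. So (S3) gives, for every $b\in\Gamma$,
\begin{align}
\delta(s,b)\leq R&\ \Longrightarrow\ \ell(a_tb)\geq f_t+\ell(b)-R',\label{eq fwd}\\
\delta(s'^{-1},b)\leq R&\ \Longrightarrow\ \ell(a_{t'-1}b)\geq f_{t'-1}+\ell(b)-R'.\label{eq bwd}
\end{align}
Since $f_{t'}<\lambda<f_t-R'$, taking $b=hs'$ in \eqref{eq fwd} shows that $\delta(s,hs')>R$. Since $f_{t-1}<\lambda-R'<f_{t'-1}-R'$, taking $b=(sh)^{-1}$ in \eqref{eq bwd} shows that $\delta(sh,s')>R$.

It remains to exclude that $\delta(s,h)\leq R$ and $\delta(h,s')\leq R$. In that case, take $b=h$ in \eqref{eq fwd} and $b=h^{-1}$ in \eqref{eq bwd}. Adding the two inequalities gives $\ell(h)\leq R'$. Moreover,
\[a_t^{-1}=s^{-1}a_{t-1}^{-1}\in\calO(s^{-1}),\qquad h^{-1}a_t^{-1}=s'a_{t'}^{-1}\in\calO(s').\]
By (S4), $h=e$ and $s'=s^{-1}$. The steps $t$ and $t'$ then use the same edge, a contradiction. This proves \eqref{eq pair}.

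By (S2), for a given $h$ at most $2C^2$ pairs $(s,s')$ satisfy \eqref{eq pair}. There are at most $3^m$ non-crossing partial matchings of $\{1,\dots,m\}$. Given the matching, first choose the unpaired letters, of which there are at most $m/3$. Then choose the pairs from the innermost outwards, so that $h$ is known each time. The number of paths in this case is at most
\[3^m(2D)^{m/3}(2C^2)^{m/2}\leq(12C)^mD^{m/3}.\]
Adding the two cases proves the proposition.
\end{proof}

Together with Theorem~\ref{thm criterion}, this gives the following.

\begin{cor}\label{cor schottky}
There is $D_0$, depending only on $C$, $\theta$ and $|\Sigma_0|$, such that for every $(C,\theta)$-Schottky set $S$ with $|S|\geq D_0$, every measure balanced on $\Sigma_0\cup S$ satisfies \eqref{eq llt}.
\end{cor}

It remains to construct arbitrarily large Schottky sets with $C$ and $\theta$ fixed.

\section{Schottky sets in groups of general type}

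Let $\Gamma$ be of kind (B), and keep the notation of Section~\ref{section buildings}. Put $\ell(a)=d(c_0,ac_0)$, so that $\delta(a,b)=\delta(a^{-1}c_0,c_0,bc_0)$. Fix a strongly regular hyperbolic element $g\in\Gamma$.

\subsection{Chambers in general position}

An exotic building has no Zariski topology. We obtain general position by counting instead. Other opposition properties of exotic buildings are studied in \cite{LLV}.

\begin{lem}\label{lem general position}
There is $C$ such that, for every $D$, there are $\xi_1,\dots,\xi_D\in\Lambda$ with the following property: each $\eta\in\chinf$ is opposite $\xi_i$ for all but at most $C$ indices $i$.
\end{lem}

\begin{proof}
For every $\eta$, the open set $\Opp(\eta)\cap\Opp(g^-)$ meets $\Lambda$, since $\Gamma$ is of general type. By minimality it contains $fg^+$ for some $f\in\Gamma$. By compactness we find a finite set $F\subseteq\Gamma$, a compact neighborhood $U$ of $g^+$ in $\chinf$ and a locally constant map $\phi\colon\chinf\to F$ such that:
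\begin{itemize}
\item $V=FU$ is contained in $\Opp(g^-)$;
\item every $\eta$ is opposite all chambers of $\phi(\eta)U$.
\end{itemize}
By Lemma~\ref{lem srh}, there is $n$ with $g^nV\subseteq U$. Fix $\xi_0\in V\cap\Lambda$. For $\mathbf f=(f_1,\dots,f_k)\in F^k$, put
\[w_0=e,\qquad w_j=f_1g^n\cdots f_jg^n,\qquad\xi(\mathbf f)=w_k\xi_0\in\Lambda.\]
Then $\xi(\mathbf f)\in w_{j-1}f_jU$ for every $j$. So $\eta$ is opposite $\xi(\mathbf f)$ unless $\mathbf f$ lies in
\[\mathrm{Bad}(\eta)=\{\mathbf f: f_j\neq\phi(w_{j-1}^{-1}\eta)\text{ for all } j\}.\]
This set has uniform probability $(1-1/|F|)^k$.

The value $\phi(\eta)$ depends only on the restriction of $\beta_\eta$ to a fixed ball. Hence $\mathrm{Bad}(\eta)$ depends only on the restriction of $\beta_\eta$ to $B(c_0,C_1k)$, for a constant $C_1\geq1$. By \eqref{eq shadow}, this restriction is determined by the first $\lceil16K_0C_1k\rceil$ steps of a $K_0$-regular gallery from $c_0$ to $\eta$. As $X$ is uniformly locally finite, there are at most $e^{C_2k}$ distinct sets $\mathrm{Bad}(\eta)$.

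Choose $C$ with $e^{C_2}(1-1/|F|)^{C+1}<1$. Sample $D$ elements of $F^k$ independently and uniformly. The probability that $C+1$ of them lie in a common set $\mathrm{Bad}(\eta)$ is at most
\[D^{C+1}e^{C_2k}(1-1/|F|)^{k(C+1)}.\]
This is less than $1$ for large $k$.
\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem~\ref{thm llt} for kind \textup{(B)}]
Let $C$ be given by Lemma~\ref{lem general position}. Let $K$ be given by Lemma~\ref{lem srh} for both $g$ and $g^{-1}$, and put $\theta=1/(10K)$. By Corollary~\ref{cor schottky}, it suffices to construct a $(C,\theta)$-Schottky set of any even cardinality $D=2p$. Choose $\xi_1,\dots,\xi_D$ as in Lemma~\ref{lem general position}.

We first find $R>0$ and open neighborhoods $V_i$ of $\xi_i$ in $\chbar$ such that, for every chamber $x$ and all but at most $C$ indices $i$,
\begin{equation}\label{eq neighborhoods}
\delta(x,c_0,y)\leq R\qquad\text{for all chambers } y\in V_i.
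\end{equation}
By Lemma~\ref{lem opposite} and compactness, this can be achieved for all $x$ in a neighborhood of $\chinf$. An arbitrary chamber $x$ lies on a minimal gallery from $c_0$ to some chamber $x'$ of that neighborhood. The triangle inequality gives $\delta(x,c_0,y)\leq\delta(x',c_0,y)$, so \eqref{eq neighborhoods} holds for $x$ too.

The set $B=\{h\in\Gamma:\ell(h)\leq R+1\}$ is finite and symmetric. The limit set is perfect, the action on it is topologically free, and the orbits $\Gamma g^\pm$ are dense in it. We can therefore choose, one at a time, points $\eta_i\in V_i\cap\Lambda$ of the form
\[\eta_i=a_ig^+,\qquad\eta_{p+i}=b_ig^-\qquad(1\leq i\leq p)\]
such that
\begin{equation}\label{eq free}
h\in B\ \text{ and }\ \eta_i=h\eta_j\quad\Longrightarrow\quad h=e\ \text{ and }\ i=j.
\end{equation}
Put $s_i=a_ig^Nb_i^{-1}$ and $s_{p+i}=s_i^{-1}$ for $1\leq i\leq p$. Let $S=\{s_1,\dots,s_D\}$ and $L=\max_i\ell(s_i)$. By Lemma~\ref{lem srh}, $s_ic_0\to\eta_i$ as $N\to\infty$, and $c_0$ is joined to $s_ic_0$ by a $K$-regular gallery for large $N$. In particular $|S|=D$ for large $N$. We check the axioms for large $N$.

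Since $\ell(s_i)=\ell(g^N)+O(1)\to\infty$, both (S1) and the inequality $R'\leq\theta L/200$ hold. Axiom (S2) follows from \eqref{eq neighborhoods}. We have $\theta L\leq\ell(s)/(8K)$ for $s\in S$. Under the hypotheses of (S3), Lemma~\ref{lem straight} applies to the chambers $a^{-1}c_0$, $c_0$, $sc_0$ and $sbc_0$. It gives $\delta(as,b)=\delta(s,b)\leq R$.

Finally, suppose that (S4) fails for infinitely many $N$. Along a subsequence it fails with fixed $h\in B$, $i$ and $j$, where $h\neq e$ or $i\neq j$. Take $x_N\in\calO(s_i)\cap h\calO(s_j)$. By \eqref{eq shadow}, $x_Nc_0\to\eta_i$ and $h^{-1}x_Nc_0\to\eta_j$. Thus $\eta_i=h\eta_j$, contrary to \eqref{eq free}.
\end{proof}

\section{Random generating sets in Lie groups}

Let $\Gamma$ be of kind (L), with ambient group $H$. We prove Theorem~\ref{thm generic}, which contains the remaining case of Theorem~\ref{thm llt}.

\subsection{Random matrix products}

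Let $\mathfrak n$ be the nilradical of a minimal parabolic subalgebra of $\mathfrak h$, and let $q=\dim\mathfrak n$. The $H$-orbit of the line $\wedge^q\mathfrak n$ spans an irreducible proximal subrepresentation $V$ of $\wedge^q\mathfrak h$. The map $H\to\SL(V)$ is proper, and no non-trivial element acts by a scalar. By Zariski density, $\Gamma$ acts strongly irreducibly on $V$ and contains a proximal element; see \cite{GM} and \cite[Chapter~6]{BQ}. The same holds for the dual representation.

Identify $V$ with Euclidean $\bbR^k$, and let $a^\vee$ be the inverse transpose of $a$. The length function
\[\ell(a)=\log\|a\|+\log\|a^\vee\|\]
is proper on $\Gamma$. We have $\delta(a,b)=\delta_1(a,b)+\delta_1(a^\vee,b^\vee)$, where
\[\delta_1(a,b)=\log\frac{\|a\|\|b\|}{\|ab\|}\geq0.\]
Using the singular value decomposition, write
\[a=\|a\|\bigl(v(a)u(a)^T+E(a)\bigr).\]
Here $v(a)$ and $u(a)$ are top singular unit vectors, and $\|E(a)\|$ is the ratio of the second singular value to the first.

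Let $(Z_N)$ be the right random walk with step distribution $\mu_0$. We use two theorems of Furstenberg, Kesten, Guivarc'h and Raugi; see \cite[Part~A, Chapter~III]{BL} or \cite[Chapter~4]{BQ}.
\begin{enumerate}[label=(R\arabic*)]
\item The logarithms of the singular values of $Z_N$, divided by $N$, converge almost surely to constants $\lambda_1\geq\dots\geq\lambda_k$. Moreover $\lambda_1>\lambda_2$ and $\lambda_{k-1}>\lambda_k$.
\item The lines $\bbR v(Z_N)$ and $\bbR v(Z_N^\vee)$ converge almost surely. The law of each limit gives zero mass to every proper subspace.
\end{enumerate}
They also apply to the reflected measure $\check\mu_0(a)=\mu_0(a^{-1})$.

\subsection{Verification of the axioms}

\begin{proof}[Proof of Theorem~\ref{thm generic}]
Put $C=2(k-1)$, and choose $\theta>0$ with
\[4\theta(\lambda_1-\lambda_k)<\min(\lambda_1-\lambda_2,\lambda_{k-1}-\lambda_k).\]
Fix $p$. Put $D=2p$, $s_{p+i}=s_i^{-1}$, $S=\{s_1,\dots,s_D\}$ and $L=\max_i\ell(s_i)$. By Corollary~\ref{cor schottky}, it suffices to show that $S$ is a $(C,\theta)$-Schottky set of cardinality $D$ with probability tending to $1$.

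For $i\leq p$, realize $s_i$ as $Z_{\lceil N/2\rceil}(\check Z_{\lfloor N/2\rfloor})^{-1}$. Here $Z$ and $\check Z$ are independent walks with step distributions $\mu_0$ and $\check\mu_0$, and different indices use independent copies. The pair $(Z_{\lceil N/2\rceil},s_i)$ has the law of $(Z_{\lceil N/2\rceil},Z_N)$. By (R2), $\bbR v(s_i)$ converges in probability to the limit line of $Z$. In the same way, $\bbR v(s_i^{-1})$ converges in probability to the limit line of $\check Z$. This also applies to the dual representation.

Thus the lines $\bbR v(s_i)$, $1\leq i\leq D$, converge in probability to independent lines $\bbR v_i$. Likewise the $\bbR v(s_i^\vee)$ converge to independent lines $\bbR v_i^\vee$. By (R2), the following hold almost surely.
\begin{itemize}
\item Any $k$ of the $v_i$ are linearly independent, and so are any $k$ of the $v_i^\vee$.
\item If $h\in\Gamma$ and $\bbR v_i=\bbR hv_j$, then $h=e$ and $i=j$.
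\end{itemize}
For the case $i=j$ of the second property, note that the eigenspaces of $h\neq e$ are proper.

Every sequence of values of $N$ tending to infinity has a subsequence along which these lines, and the normalized logarithms of the singular values of the $s_i$, converge almost surely. It suffices to check the axioms for large $N$ along such a subsequence. The $s_i$ are then distinct, and (R1) gives (S1), together with $L\to\infty$ and
\[\|E(s)\|,\ \|E(s^\vee)\|\leq\gamma:=e^{-4\theta L}\qquad(s\in S).\]

\emph{Axiom \textup{(S2)}.} We have $\|as\|\geq\|a\|\|s\|\,|\langle u(a),v(s)\rangle|$. By linear independence and compactness of the sphere, there is $c_1\in(0,1)$, independent of large $N$, with the following property. For every unit vector $u$, at most $k-1$ elements $s\in S$ satisfy $|\langle u,v(s)\rangle|<c_1$, and the same holds for the vectors $v(s^\vee)$. So (S2) holds with $R=2\log(1/c_1)$. For large $N$ we have $R'\leq\theta L/200$.

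\emph{Axiom \textup{(S3)}.} Put $\alpha=e^{-\delta_1(a,s)}$ and $\beta=e^{-\delta_1(s,b)}$. Both are at least $e^{-\theta L}$. We have $\|av(s)\|\geq(\alpha-\gamma)\|a\|$ and $\|b^Tu(s)\|\geq(\beta-\gamma)\|b\|$. Hence
\[\frac{\|asb\|}{\|a\|\|s\|\|b\|}\geq(\alpha-\gamma)(\beta-\gamma)-\gamma\geq\alpha\beta\bigl(1-3e^{-2\theta L}\bigr).\]
This gives $\delta_1(as,b)\leq\delta_1(s,b)+1/2$ for large $N$. Adding the dual inequality proves (S3).

\emph{Axiom \textup{(S4)}.} If $x\in\calO(s)$, then $x/\|x\|$ is within $e^{-3\theta L}$ of a matrix with image in $\bbR v(s)$. Suppose that (S4) fails for infinitely many $N$. Since $\ell$ is proper, we may assume that it fails with fixed $h$, $i$ and $j$, where $h\neq e$ or $i\neq j$. Take $x_N\in\calO(s_i)\cap h\calO(s_j)$. A limit point of $x_N/\|x_N\|$ is a non-zero matrix whose image lies in both $\bbR v_i$ and $\bbR hv_j$. These lines are distinct, a contradiction.
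\end{proof}

\end{document}
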